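\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{leftmargin=*, label=(\roman*)}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\T{\mathbb{T}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\one{\mathbf{1}}
\def\Fb{{\rm F}_{\rm b}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}

\title[Minimax regret of adversarial bandits]{Chernoff approximations, Hermite zeros and the minimax regret of adversarial bandits}
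\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the leading term of the minimax pseudo-regret in the $K$-armed bandit problem
with an adaptive adversary. For rewards in $[0,1]$ and $n\geq K$ rounds, it equals
$\frac12h_K\sqrt n$ up to an error of at most $5K\log(en/K)$, where $h_K$ is the largest zero
of the $K$-th probabilists' Hermite polynomial. Moreover, it never exceeds $\sqrt{Kn}$. This
improves the bound $\sqrt{2Kn}$, also for oblivious adversaries, and the constant one is
optimal for adaptive adversaries. The proof encloses the value of the game between two monotone
Chernoff-type approximations, whose common limit is given in terms of the matching polynomial
of the complete graph. As applications, we identify the asymptotic Pareto regret frontier and
show that Thompson sampling attains the optimal constant in the Bayesian version of the game.

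\smallskip
\textit{Key words:} adversarial bandit, minimax regret, convex monotone semigroup, Chernoff
approximation, matching polynomial, Thompson sampling
\smallskip\\
\textit{MSC 2020:} Primary 68Q32; 91A26; Secondary 47H20; 05C31; 62C20
\end{abstract}

\maketitle

\section{Introduction}

In this article, we compute the sharp constant in the minimax regret of the adversarial
multi-armed bandit problem. In each of $n$ rounds, an adversary assigns rewards in $[0,1]$ to
$K\geq2$ arms, while a learner pulls one arm and observes only the reward of this arm. The
adversary may react to earlier actions of the learner. Performance is measured by the
pseudo-regret, i.e., the largest expected shortfall relative to a fixed arm, cf.\ Audibert and
Bubeck~\cite{AB} and Bubeck and Cesa-Bianchi~\cite{BCB}, and we denote its minimax value by
$\Reg(K,n)$. Auer et al.~\cite{ACFS} obtained the lower bound $\frac1{20}\min\{\sqrt{Kn},n\}$
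and an upper bound of order $\sqrt{Kn\log K}$. The logarithm was removed in~\cite{AB}, and
Audibert et al.~\cite{ABL} proved the bound $2\sqrt{2Kn}$. For oblivious adversaries, which fix
all rewards in advance, Lattimore and Szepesv\'ari~\cite{LS} reached $\sqrt{2Kn}$, and Zimmert
and Lattimore~\cite{ZL} attained $\sqrt{2Kn}+48K$ with an explicit algorithm. As far as we know,
$\sqrt2$ is the best constant in the literature, and the limit of $\Reg(K,n)/\sqrt n$ has not
been determined for any $K$.

Much more is known when the learner observes all rewards. In that case, the minimax regret is
asymptotic to $\sqrt{n/(2\pi)}$ for two arms, cf.\ Cover~\cite{Cover}, and to
$\sqrt{(n/2)\log K}$ for many arms, cf.\ Cesa-Bianchi et al.~\cite{CFHHSW}. For fixed $K$, the
scaling limit solves a fully nonlinear equation, see Drenska and Kohn~\cite{DK}, which has been
solved explicitly for a few small values of $K$, see, e.g., Bayraktar et al.~\cite{BEZ4}. Under
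bandit feedback, Kobzar and Kohn~\cite{KK} analyzed a symmetric stochastic problem with two arms
by similar methods. Moreover, Bayraktar et al.~\cite{BEZ} derived regret bounds under partial
monitoring from smooth sub- and supersolutions of an equation on the Wasserstein space.

Let $h_K$ be the largest zero of the Hermite polynomial $\He_K$, where $\He_0=1$, $\He_1(s)=s$
and $\He_{k+1}(s)=s\He_k(s)-k\He_{k-1}(s)$. Theorem~\ref{thm:main} and Theorem~\ref{thm:all}
below show that
\begin{equation}\label{eq:intro}
 \Big|\Reg(K,n)-\frac{h_K}{2}\sqrt n\Big|\leq5K\log\frac{en}{K}
 \quad\mbox{and}\quad \Reg(K,n)\leq\sqrt{Kn},
\end{equation}
where the first estimate holds for all $n\geq K$ and the second one for all $n\in\N$. Hence,
the minimax value is asymptotic to $\frac12h_K\sqrt n$ whenever $n/K\to\infty$. The constant is
$\frac12$ for two arms and $\frac12\sqrt3$ for three arms, and it behaves like $\sqrt K$ for many
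arms. The upper bounds apply in particular to oblivious adversaries. The lower bound uses
adaptivity, and we do not determine the optimal constant for oblivious adversaries. Our learners
are obtained from a minimax theorem, and we make no claim about their computational cost.

The approach resembles that of Blessing, Kupper and Nendel~\cite{BKN}, whose terminology we use. There, iterations of one-step
operators are treated as Chernoff-type approximations of a convex monotone semigroup.
Convergence follows from stability and a computation at the level of the generator, so that
different schemes with the same generator have the same limit. We refer to Barles and
Souganidis~\cite{BS} for the counterpart in the theory of viscosity solutions. Here, we enclose
the value of the game between the iterates of two monotone operators $I\leq J$ which act on
functions on the simplex. The operator $I$ describes an adversary who moves first and $J$, which
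is convex, describes a learner who uses Thompson sampling. Although they differ in every single
step, they have the same first-order behaviour. The results in~\cite{BKN} do not apply directly,
since $I$ is not convex, there is no translation structure on the simplex and the generator is
infinite at the relevant initial value. Our proof rests
on the explicit construction of the relevant orbit. It is the support function of a
convex set defined by matching polynomials, and the consistency of both schemes along this orbit
is the content of Theorem~\ref{thm:cons}.

Several ingredients are classical. Recursions for posterior beliefs and the dual description by
sets of guaranteed payoff vectors come from repeated games, cf.\ Aumann and Maschler~\cite{AM},
Blackwell~\cite{Blackwell} and De Meyer~\cite{DeMeyer}. The analysis of adversarial problems by
Thompson sampling is due to Russo and Van Roy~\cite{RVR} and Bubeck et al.~\cite{BDKP}, and the
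potential $\sum_i\sqrt{p_i}$ in Theorem~\ref{thm:all} is the one from~\cite{AB,LS}. The reality of
the zeros of matching polynomials and the identity~\eqref{eq:CD} go back to Heilmann and
Lieb~\cite{HL}. The path tree is due to Godsil~\cite{Godsil}, see also Amini~\cite{Amini} for its
use in describing the associated convex sets. We prove the facts about matching polynomials that
we need in the appendix.

Section~\ref{sec:examples} contains some consequences. In Subsection~\ref{sec:values}, we
evaluate the constant for few and for many arms. In Subsection~\ref{sec:pareto}, we describe all
regret vectors that a learner can guarantee, cf.\ Koolen~\cite{Koolen} and
Lattimore~\cite{Lattimore}. Finally, Subsection~\ref{sec:TS} deals with the Bayesian regret of
Thompson sampling.

\section{Setup and main results}\label{sec:main}

\subsection{Basic notation and the bandit problem}

Fix $K\geq2$ and let $[K]:=\{1,\dots,K\}$. We denote by $e_1,\dots,e_K$ the unit vectors of
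$\R^K$, by $\one$ their sum and by $p\circ q$ the componentwise product. Let
$\Delta\subset\R^K_+$ be the probability simplex and $\Delta^\circ$ its relative interior. The
space $\Fb(\Delta)$ of bounded functions $f\colon\Delta\to\R$ carries the supremum norm. Every
such function is extended to $\R^K_+$ by $f(cp):=cf(p)$ for $c\geq0$ and $p\in\Delta$.

From now on, rewards take values in $[-1,1]$, which doubles all regrets.

\begin{definition}
 A learner $\pi$ is a sequence of stochastic kernels $\pi_t$ from $([K]\times[-1,1])^{t-1}$ to
 $[K]$. An adversary $\sigma$ is a sequence of stochastic kernels $\sigma_t$ from
 $([K]\times[-1,1]^K)^{t-1}$ to $[-1,1]^K$. In round $t$, the arm
 $A_t\sim\pi_t((A_s,g_{s,A_s})_{s<t})$ and the reward vector $g_t\sim\sigma_t((A_s,g_s)_{s<t})$
 are drawn independently given the past. We define
 \[ R_{n,i}(\pi,\sigma):=\E\bigg[\sum_{t=1}^n(g_{t,i}-g_{t,A_t})\bigg]
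    \quad\mbox{and}\quad
    R_n^*:=\inf_\pi\sup_\sigma\max_{i\in[K]}R_{n,i}(\pi,\sigma), \]
 so that $R_n^*=2\Reg(K,n)$. A learner $\pi$ guarantees $y\in\R^K$ if
 $R_{n,i}(\pi,\sigma)\leq y_i$ for all $i$ and $\sigma$. The set of all vectors that are
 guaranteed by some learner is denoted by $\cR_n$.
\end{definition}

Following one learner with probability $\alpha$ and another one otherwise defines a learner,
whose kernels are given by Bayes' formula and depend measurably on $\alpha$. Hence, the set
$\cR_n$ is convex. Moreover, it holds $2n\one\in\cR_n$ and $\cR_n+\R^K_+=\cR_n\subset\R^K_+$.
We define
\[ U_n(p):=\inf_{y\in\cR_n}p\cdot y\quad\mbox{for all }p\in\R^K_+. \]
The order of an infimum and a maximum may be exchanged for continuous bi-affine functions on a
product of two convex sets if the maximum is taken over a compact set, see~\cite{Sion}.
In particular,
\begin{equation}\label{eq:RU}
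 R_n^*=\inf_{y\in\cR_n}\max_{p\in\Delta}p\cdot y=\max_{p\in\Delta}U_n(p).
\end{equation}

Next, we introduce the limit. For $S\subset[K]$ and $y\in\R^K$, the matching polynomial is given by
\[ Q_S(y):=\sum_M(-1)^{|M|}\prod_{i\in S\setminus\bigcup M}y_i, \]
where $M$ runs through all collections of disjoint two-element subsets of $S$. For instance,
$Q_\emptyset=1$, $Q_{\{1\}}=y_1$ and $Q_{\{1,2\}}=y_1y_2-1$. Let
\[ \cH:=\{y\in\R^K\colon Q_S(y)\geq0\mbox{ for all }S\subset[K]\}
   \quad\mbox{and}\quad v(p):=\inf_{y\in\cH}p\cdot y \]
for all $p\in\R^K_+$. The function $v$ is non-negative, concave and upper semicontinuous on a
polyhedral set and therefore continuous, see~\cite[Theorem~10.2]{Rockafellar}. By
Corollary~\ref{cor:H},
\begin{equation}\label{eq:maxv}
 \max_{p\in\Delta}v(p)=h_K\leq2\sqrt{K-1}.
\end{equation}

\subsection{Stability of two monotone schemes}

Let $m\in[-1,1]^{K\times K}$ be a matrix with rows $m_1,\dots,m_K$. The entry $m_{ai}$ should be
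read as the mean reward of arm $a$ if the learner is going to be compared with arm $i$. For every
$f\in\Fb(\Delta)$, $p\in\Delta$ and $a\in[K]$, we set
\[ F_a(f,m,p):=\sum_{i=1}^Kp_i(m_{ii}-m_{ai})+\sum_\pm f\Big(p\circ\frac{\one\pm m_a}{2}\Big) \]
and define the one-step operators $I,J\colon\Fb(\Delta)\to\Fb(\Delta)$ by
\[ (If)(p):=\sup_m\min_{a\in[K]}F_a(f,m,p)\quad\mbox{and}\quad
   (Jf)(p):=\sup_m\sum_{a=1}^Kp_aF_a(f,m,p). \]
Rearranging the sum yields
\begin{equation}\label{eq:J}
 (Jf)(p)=\sup_m\sum_{a=1}^Kp_a\bigg(m_{aa}-p\cdot m_a
   +\sum_\pm f\Big(p\circ\frac{\one\pm m_a}{2}\Big)\bigg).
\end{equation}
Both operators are monotone and commute with the addition of constants. Consequently, they are
contractions, i.e.,
\begin{equation}\label{eq:stab}
 \max\{\|If-Ig\|_\infty,\|Jf-Jg\|_\infty\}\leq\|f-g\|_\infty
 \quad\mbox{for all }f,g\in\Fb(\Delta).
\end{equation}
In addition, the operator $J$ is convex, and it holds $I\leq J$ and $0\leq I0\leq J0\leq2$.

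\begin{lemma}\label{lem:sandwich}
 It holds $I^n0\leq U_n\leq J^n0$ for all $n\in\N$.
\end{lemma}
\begin{proof}
 Since $U_0=0$ and both operators are monotone, it is enough to show that
 $IU_n\leq U_{n+1}\leq JU_n$. Let $p\in\Delta$. For $q\in\Delta$, $m\in[-1,1]^{K\times K}$ and a
 family $z=(z^{a,\pm})_{a\in[K]}$ of vectors in $\cR_n$, we write
 \[ G_i(q,m,z):=\sum_{a=1}^Kq_a\bigg(m_{ii}-m_{ai}+\sum_\pm\frac{1\pm m_{ai}}{2}z_i^{a,\pm}\bigg). \]
 This expression depends only on the $i$-th column of $m$. By definition of $U_n$,
 \begin{equation}\label{eq:G}
  \inf_z\sum_{i=1}^Kp_iG_i(q,m,z)=\sum_{a=1}^Kq_aF_a(U_n,m,p).
 \end{equation}

 First, we prove the lower bound. Let $\pi$ guarantee $y\in\cR_{n+1}$ and let $q:=\pi_1$. Denote
 by $\pi^{a,\pm}$ the continuation of $\pi$ after the observation $(a,\pm1)$ and define
 $z_i^{a,\pm}:=\sup_\sigma R_{n,i}(\pi^{a,\pm},\sigma)$, so that $z^{a,\pm}\in\cR_n$. Fix $m$ and
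 $i$. Consider an adversary who draws $g_1\in\{-1,1\}^K$ with $\E[g_{1,a}]=m_{ai}$ for all $a$
 and, if $(A_1,g_{1,A_1})=(a,\pm1)$, continues with an almost maximizer in the definition of
 $z_i^{a,\pm}$. We obtain $y_i\geq G_i(q,m,z)$. Equation~\eqref{eq:G} implies
 $p\cdot y\geq\min_aF_a(U_n,m,p)$ and therefore $U_{n+1}(p)\geq(IU_n)(p)$.

 Second, we prove the upper bound. Given $z$, consider a learner who draws $A_1\sim p$ and, if
 $A_1=a$, continues with probability $\frac12(1\pm g_{1,a})$ with a learner guaranteeing
 $z^{a,\pm}$. Conditionally on the first round, every adversary continues as an adversary for the
 game with $n$ rounds. Since $A_1$ and $g_1$ are independent, the regret relative to arm $i$ is at
 most $\max_mG_i(p,m,z)$. The columns of $m$ can be optimized separately, so that
 \[ U_{n+1}(p)\leq\inf_z\max_m\sum_{i=1}^Kp_iG_i(p,m,z). \]
 By the minimax theorem and equation~\eqref{eq:G}, the right-hand side equals $(JU_n)(p)$.
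\end{proof}

\begin{remark}\label{rem:gen}
 The following formal computation explains the definition of $v$ and is not used in the proofs.
 For $\delta>0$, let $I_\delta f:=\sqrt\delta\,I(f/\sqrt\delta)$ and define $J_\delta$ in the same
 way. Then $I_\delta^n0=\sqrt\delta\,I^n0$ and $J_\delta^n0=\sqrt\delta\,J^n0$ are Chernoff-type
 approximations with step size $\delta$. Inserting $m_{ai}=\sqrt\delta(\xi_i^a/p_i+b_a)$ with
 $\xi^a\cdot\one=0$ and expanding to second order leads, for both schemes, to the convex generator
 \[ (Af)(p)=\sum_{a=1}^K\sup_{\xi\cdot\one=0}\Big(\xi_a+\frac{p_a}{2}\,\xi^T\nabla^2f(p)\xi\Big). \]
 Indeed, the offsets $b_a$ do not contribute to $J$ at this order, while in $I$ they can be used
 to make the $K$ terms in the minimum equal. If $\partial_tV=AV$ and $V(0,\cdot)=0$, the conjugate
 $W(t,x):=\max_{p\in\Delta}(p\cdot x+V(t,p))$ satisfies
 \[ \partial_tW=\frac12\sum_{a=1}^K\frac{\partial_a^2W}{\partial_aW}
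    \quad\mbox{and}\quad W(0,x)=\max_{a\in[K]}x_a. \]
 This equation is solved by the largest zero of
 $s\mapsto\exp(-\frac t2\partial_s^2)\prod_a(s-x_a)$. For $t=1$, the latter polynomial is
 $Q_{[K]}(s\one-x)$, which suggests that $V(t,p)=\sqrt t\,v(p)$.
\end{remark}

\subsection{Consistency and convergence}

Let $V_n:=\sqrt n\,v$ for all $n\in\N$.

\begin{theorem}\label{thm:cons}
 For every $n\in\N$, it holds on $\Delta$ that
 \[ V_{n+1}-\frac{10K}{n}\leq IV_n\leq JV_n\leq V_{n+1}+\frac{10K}{n}. \]
\end{theorem}
\begin{proof}
 Since $v$ is continuous and $m$ ranges over a compact set, the functions $IV_n$ and $JV_n$ are
 continuous. Hence, it is enough to consider $p\in\Delta^\circ$. Choose $y\in\cH$ as in
 Lemma~\ref{lem:min} and define
 \[ r:=v(p)=p\cdot y\quad\mbox{and}\quad E_a:=y_a-\frac r2\quad\mbox{for all }a\in[K]. \]
 Lemma~\ref{lem:zeros} and inequality~\eqref{eq:maxv} yield
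 \begin{equation}\label{eq:E}
  0<E_a\leq y_a,\qquad\sum_{a=1}^Kp_aE_a=\frac r2\quad\mbox{and}\quad
  \sum_{a=1}^Kp_ay_aE_a\leq3K.
 \end{equation}

 First, we show that
 \begin{equation}\label{eq:upper}
  (JV_n)(p)\leq\sqrt n\,r+\frac{r}{2\sqrt n}+\frac{9K}{n}.
 \end{equation}
 Fix $a\in[K]$ and let $d_1,\dots,d_{K-1}\geq1/y_a$ and $\psi$ be as in Lemma~\ref{lem:zeros}.
 Define
 \[ \beta:=\min\Big\{1,\frac{y_a}{\sqrt n}\Big\}\quad\mbox{and}\quad s_\pm:=\frac{\beta\pm1}{\sqrt n}. \]
 If $\beta=1$, then $s_-=0$. Otherwise, it holds $\beta\sqrt n\,d_j\geq1$ and thus
 $\sqrt n\,d_j+\beta-1\geq(1-\beta)\sqrt n\,d_j$ for all $j$. In both cases, we obtain
 $s_\pm>-\min_jd_j$ and
 \begin{equation}\label{eq:psi}
  \sqrt n\,p_a\psi(s_\pm)=p_a\sum_{j=1}^{K-1}\frac{(\beta\pm1)^2}{d_j^2(\sqrt n\,d_j+\beta\pm1)}
  \leq\frac{(1+\beta)^2}{\sqrt n}\,p_a\sum_{j=1}^{K-1}d_j^{-3}
  \leq\frac{(1+3\beta)E_a}{\sqrt n}.
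 \end{equation}
 By Lemma~\ref{lem:zeros}(ii), the vectors
 $z^\pm:=y+s_\pm(\one-e_a/p_a)+\psi(s_\pm)e_a$ belong to $\cH$. Hence, for every
 $m_a\in[-1,1]^K$,
 \begin{align*}
  \sum_\pm V_n\Big(p\circ\frac{\one\pm m_a}{2}\Big)
  &\leq\sqrt n\sum_\pm\sum_{i=1}^Kp_i\frac{1\pm m_{ai}}{2}z_i^\pm\\
  &=\sqrt n\,r+p\cdot m_a-m_{aa}+\sqrt n\,p_a\sum_\pm\frac{1\pm m_{aa}}{2}\psi(s_\pm),
 \end{align*}
 where the terms containing $\beta$ cancel due to $p\cdot(\one-e_a/p_a)=0$. It follows from
 equation~\eqref{eq:J} and inequality~\eqref{eq:psi} that
 \[ (JV_n)(p)\leq\sqrt n\,r+\sum_{a=1}^K\frac{p_aE_a}{\sqrt n}\Big(1+\frac{3y_a}{\sqrt n}\Big). \]
 In view of~\eqref{eq:E}, this proves inequality~\eqref{eq:upper}.

 Second, we show that
 \begin{equation}\label{eq:lower}
  (IV_n)(p)\geq\sqrt n\,r+\frac{r}{2\sqrt n}-\frac{9K}{n}.
 \end{equation}
 To do so, let $\epsilon_a:=8y_a^2/n$. We construct a matrix $m$ such that, for every $a\in[K]$,
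 \begin{equation}\label{eq:row}
  m_{aa}=\frac{(1-\epsilon_a)^+E_a}{\sqrt n}\quad\mbox{and}\quad
  \sum_\pm V_n\Big(p\circ\frac{\one\pm m_a}{2}\Big)-p\cdot m_a\geq\sqrt n\,r.
 \end{equation}
 If $\epsilon_a>1$, we take $m_a:=0$. Otherwise, let $\rho$ and $\chi$ be the functions on the
 tree $\T_a$ from Lemma~\ref{lem:tree}(ii) and define
 \[ \ell:=\frac{(1+\epsilon_a)E_a}{\sqrt n},\qquad
    \mu_u:=\frac{2\chi_u-r}{\sqrt n}-\ell\quad\mbox{and}\quad
    m_{ai}:=\frac1{p_i}\sum_{u\colon[u]=i}\rho_u\mu_u. \]
 Since $0\leq\chi\leq y_a$ and $0\leq\sqrt n\,\ell\leq2E_a=2y_a-r$, it holds
 $|\mu_u|\leq2y_a/\sqrt n$, i.e., $\mu_u^2\leq\epsilon_a/2$. As $m_{ai}$ is an average of values
 of $\mu$, we obtain $m_a\in(-1,1)^K$. The root $o$ is the only vertex with $[o]=a$, and it
 satisfies $\chi_o=y_a$. This yields the first part of~\eqref{eq:row}. Furthermore, the identity
 $\sum_u\rho_u\chi_u=r/2$ implies $p\cdot m_a=-\ell$. We apply Lemma~\ref{lem:tree}(i) to the two
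 functions $\frac12\rho(1\pm\mu)$, whose marginals are $\frac12p\circ(\one\pm m_a)$. Together with
 Lemma~\ref{lem:BC}(ii) and Lemma~\ref{lem:tree}(ii), this gives
 \begin{align*}
  \sum_\pm v\Big(p\circ\frac{\one\pm m_a}{2}\Big)
  &\geq2\sum_{\{u,w\}}\sqrt{\rho_u\rho_w}\,\BC(\mu_u,\mu_w)\\
  &\geq r-\frac{1+\epsilon_a}{n}\sum_{\{u,w\}}\sqrt{\rho_u\rho_w}\,(\chi_u-\chi_w)^2
  =r-\frac{\ell}{\sqrt n},
 \end{align*}
 which is the second part of~\eqref{eq:row}. Since
 $(1-\epsilon_i)^+\geq1-\sqrt{\epsilon_i}\geq1-3y_i/\sqrt n$, we conclude that
 \[ F_a(V_n,m,p)\geq\sqrt n\,r+\sum_{i=1}^Kp_im_{ii}
    \geq\sqrt n\,r+\sum_{i=1}^K\frac{p_iE_i}{\sqrt n}\Big(1-\frac{3y_i}{\sqrt n}\Big) \]
 for every $a\in[K]$. Now, inequality~\eqref{eq:lower} follows from~\eqref{eq:E}.

 Third, it holds $0\leq\sqrt n+\frac1{2\sqrt n}-\sqrt{n+1}\leq\frac18n^{-3/2}$ and
 $0\leq r\leq2\sqrt K$. Hence, replacing $\sqrt n\,r+\frac r{2\sqrt n}$ by $V_{n+1}(p)$
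 in~\eqref{eq:upper} and~\eqref{eq:lower} causes an error of at most $K/n$.
\end{proof}

\begin{theorem}\label{thm:main}
 Let $n\geq K$ and $\eta_n:=10K\log(en/K)$. Then, the following statements are valid:
 \begin{enumerate}
  \item It holds $\|I^n0-V_n\|_\infty\leq\eta_n$ and $\|J^n0-V_n\|_\infty\leq\eta_n$.
  \item It holds $|U_n(p)-\sqrt n\,v(p)|\leq\eta_n$ for all $p\in\Delta$.
  \item It holds $|R_n^*-h_K\sqrt n|\leq\eta_n$.
 \end{enumerate}
\end{theorem}
\begin{proof}
 The functions $I^K0$, $J^K0$ and $V_K$ take values in $[0,2K]$. For every $k\geq K$,
 inequality~\eqref{eq:stab} and Theorem~\ref{thm:cons} imply
 \[ \|I^{k+1}0-V_{k+1}\|_\infty\leq\|I^k0-V_k\|_\infty+\|IV_k-V_{k+1}\|_\infty
    \leq\|I^k0-V_k\|_\infty+\frac{10K}{k}, \]
 and the same estimate holds for $J$. Since $K\geq2$, we have
 \begin{equation}\label{eq:sum}
  2K+\sum_{k=K}^{n-1}\frac{10K}{k}\leq2K+10+10K\log\frac nK\leq\eta_n,
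 \end{equation}
 which proves statement~(i). Statement~(ii) follows from Lemma~\ref{lem:sandwich}, and
 statement~(iii) follows from equation~\eqref{eq:RU} and equation~\eqref{eq:maxv}.
\end{proof}

In the notation of Remark~\ref{rem:gen}, statement~(i) shows that $I_\delta^n0$ and $J_\delta^n0$
converge uniformly to $\sqrt t\,v$ as $\delta\to0$ and $n\delta\to t>0$.

\subsection{A bound for all horizons}

If $v$ is replaced by a simpler function, the upper bound holds without an error term.
Let $w(p):=2\sum_i\sqrt{p_i}$ for all $p\in\Delta$.

\begin{theorem}\label{thm:all}
 It holds $J(\sqrt n\,w)\leq\sqrt{n+1}\,w$ for all $n\geq0$. In particular, we obtain
 $U_n\leq\sqrt n\,w$ and $R_n^*\leq2\sqrt{Kn}$ for all $n\in\N$.
\end{theorem}
\begin{proof}
 The extension of $w$ to $\R^K_+$ is given by $w(q)=2\sqrt{q\cdot\one}\sum_i\sqrt{q_i}$. Hence, for
 every $p\in\Delta$ and $m_a\in[-1,1]^K$,
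 \[ \sum_\pm w\Big(p\circ\frac{\one\pm m_a}{2}\Big)=2\sum_{i=1}^K\sqrt{p_i}\,\BC(m_{ai},p\cdot m_a). \]
 We use $\BC\leq1$ for $i\neq a$ and Lemma~\ref{lem:BC}(i) for $i=a$ to obtain
 \[ m_{aa}-p\cdot m_a+\sqrt n\sum_\pm w\Big(p\circ\frac{\one\pm m_a}{2}\Big)
    \leq2\sqrt{1+np_a}+2\sum_{i\neq a}\sqrt{np_i}. \]
 Equation~\eqref{eq:J} and the Cauchy--Schwarz inequality imply
 \[ (J(\sqrt n\,w))(p)\leq2\sum_{a=1}^K\sqrt{p_a}
    \Big(\sqrt{p_a}\sqrt{1+np_a}+\sqrt{1-p_a}\sqrt{n(1-p_a)}\Big)\leq\sqrt{n+1}\,w(p). \]
 By induction, it holds $J^n0\leq\sqrt n\,w\leq2\sqrt{Kn}$. The claim follows from
 Lemma~\ref{lem:sandwich} and equation~\eqref{eq:RU}.
\end{proof}

Dividing Theorem~\ref{thm:main}(iii) and Theorem~\ref{thm:all} by two yields~\eqref{eq:intro}.

\section{Examples}\label{sec:examples}

\subsection{Few and many arms}\label{sec:values}

The first Hermite zeros are $h_2=1$, $h_3=\sqrt3$, $h_4=(3+\sqrt6)^{1/2}$ and
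$h_5=(5+\sqrt{10})^{1/2}$. For two arms, the asymptotic value is an upper bound for every horizon.

\begin{corollary}
 It holds $\frac12\sqrt n-10\log(en/2)\leq\Reg(2,n)\leq\frac12\sqrt n$ for all $n\geq2$.
\end{corollary}
\begin{proof}
 The lower bound is contained in~\eqref{eq:intro}. For $K=2$, it holds
 $\cH=\{y\in\R^2_+\colon y_1y_2\geq1\}$ and $v(p)=2\sqrt{p_1p_2}$. The bracket in
 equation~\eqref{eq:J} with $f=V_n$ and $a=1$ equals
 $p_2(m_{11}-m_{12})+V_n(p)\BC(m_{11},m_{12})$. By Lemma~\ref{lem:BC}(i), it is at most
 $(4p_2^2+V_n(p)^2)^{1/2}$. The case $a=2$ is symmetric, and Jensen's inequality yields
 \[ (JV_n)(p)\leq\big(4p_1p_2+V_n(p)^2\big)^{1/2}=V_{n+1}(p)\quad\mbox{for all }n\geq0, \]
 where $V_0:=0$. Lemma~\ref{lem:sandwich} implies $U_n\leq V_n\leq\sqrt n$.
\end{proof}

For many arms, it holds $h_K=2\sqrt K+O(K^{-1/6})$, see~\cite[Section~6.32]{Szego}. Hence,
the estimates in~\eqref{eq:intro} have the following consequence.

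\begin{corollary}
 It holds $\Reg(K,n)/\sqrt{Kn}\to1$ as $K\to\infty$ and $n/K\to\infty$. In particular, the
 smallest constant $c$ with $\Reg(K,n)\leq c\sqrt{Kn}$ for all $K$ and $n$ is $c=1$.
\end{corollary}

\subsection{The Pareto regret frontier}\label{sec:pareto}

A learner may accept a larger regret relative to some arms in order to reduce the regret relative
to others. The possible trade-offs are described by the set $\cH$.

\begin{corollary}
 For every $n\geq K$, it holds
 \[ \sqrt n\,\cH+\eta_n\one\subset\overline{\cR_n}\subset\sqrt n\,\cH-\eta_n\one. \]
\end{corollary}
\begin{proof}
 Since $\cR_n$ is convex with $\cR_n+\R^K_+=\cR_n$, its closure consists of all $y\in\R^K$ with
 $p\cdot y\geq U_n(p)$ for all $p\in\Delta$. By Corollary~\ref{cor:H}, the set $\cH$ is described
 by $v$ in the same way. Now, the claim follows from Theorem~\ref{thm:main}(ii).
\end{proof}

For three arms, the set $\cH$ consists of all $y\in(0,\infty)^3$ with $y_1y_2y_3\geq y_1+y_2+y_3$.
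In general, equation~\eqref{eq:rec} shows that every $y\in\cH$ satisfies
$y_a\geq\sum_{b\neq a}1/y_b$ for all $a\in[K]$. Lattimore~\cite{Lattimore} proved that inequalities
of the latter type characterize the frontier of stochastic bandits up to constant factors.

\subsection{Thompson sampling}\label{sec:TS}

Let $\Theta$ be a random arm with law $p\in\Delta$ and suppose that, given $\Theta=i$, the rewards
are generated by an adversary $\sigma^i$. The Bayesian regret of a learner is
$\E[\sum_{t=1}^n(g_{t,\Theta}-g_{t,A_t})]$. This covers arbitrary priors on reward sequences, with
$\Theta$ being a best arm in hindsight. Let $\cF_t$ be generated by the observations of the
learner in the first $t$ rounds and let $p^t$ be the conditional law of $\Theta$ given
$\cF_{t-1}$. Thompson sampling is the learner who draws $A_t\sim p^t$.

\begin{corollary}
 Let $n\geq K$. For all $p$ and $(\sigma^i)_{i\in[K]}$, the Bayesian regret of Thompson sampling
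 is at most $\min\{\sqrt n\,w(p),\sqrt n\,v(p)+\eta_n\}$. Conversely, for every
 $p\in\Delta^\circ$, there exist adversaries $(\sigma^i)_{i\in[K]}$ for which every learner has
 Bayesian regret at least $\sqrt n\,v(p)-\eta_n$.
\end{corollary}
\begin{proof}
 Let $m_{ai}:=\E[g_{t,a}\mid\cF_{t-1},\Theta=i]$, where $m_{ai}:=0$ if $p_i^t=0$. Given
 $\cF_{t-1}$, the arm $A_t$ is independent of $(\Theta,g_t)$. Hence,
 \[ \E\Big[\frac{1\pm g_{t,a}}{2}\,p^{t+1}\Bigm|\cF_{t-1},A_t=a\Big]=p^t\circ\frac{\one\pm m_a}{2}. \]
 For every continuous concave $f\in\Fb(\Delta)$, homogeneity and Jensen's inequality yield
 \begin{equation}\label{eq:TS}
  \E\big[g_{t,\Theta}-g_{t,a}+f(p^{t+1})\bigm|\cF_{t-1},A_t=a\big]\leq F_a(f,m,p^t),
 \end{equation}
 with equality if the rewards take values in $\{-1,1\}$. For Thompson sampling, the average of the
 right-hand side over $A_t$ is at most $(Jf)(p^t)$. Choosing $f=\sqrt{n-t}\,w$ and summing over
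 $t$, we obtain the first bound from Theorem~\ref{thm:all}. For the second one, we choose
 $f=V_{n-t}$ for $t\leq n-K$, bound the regret in the last $K$ rounds by $2K$ and apply
 Theorem~\ref{thm:cons} and inequality~\eqref{eq:sum}.

 Conversely, in round $t\leq n-K$, let $\sigma^i$ draw rewards in $\{-1,1\}$ whose means form the
 $i$-th column of the matrix from~\eqref{eq:row}, constructed for $p^t$ and $n-t$. In the last $K$
 rounds, all rewards are zero. The posterior $p^t$ is a function of the observations which does not
 depend on the learner, and it stays in $\Delta^\circ$. By the proof of Theorem~\ref{thm:cons}, it
 holds $F_a(V_{n-t},m,p^t)\geq V_{n-t+1}(p^t)-10K/(n-t)$ for every $a$. Since~\eqref{eq:TS} is now
 an equality and $V_K\leq2K$, the claim follows from inequality~\eqref{eq:sum}.
\end{proof}

\appendix

\section{Matching polynomials}

Let $Q:=Q_{[K]}$ and $D:=\partial_1+\dots+\partial_K$. For $a\in S$, we sort the matchings of $S$
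according to the partner of $a$, if there is one. This yields
$\partial_aQ_S=Q_{S\setminus\{a\}}$ and
\begin{equation}\label{eq:rec}
 Q_S=y_aQ_{S\setminus\{a\}}-\sum_{b\in S\setminus\{a\}}Q_{S\setminus\{a,b\}}
 =y_aQ_{S\setminus\{a\}}-DQ_{S\setminus\{a\}}.
\end{equation}
In particular, it holds $Q_S(s\one)=\He_{|S|}(s)$.

\begin{lemma}\label{lem:HL}
 Let $y\in\R^K$ and $\emptyset\neq S\subset[K]$. The monic polynomial $s\mapsto Q_S(y+s\one)$ has
 only real zeros. Denoting the largest one by $\lambda_S(y)$, it holds $Q_{S'}(y+s\one)\geq0$ for
 all $S'\subset S$ if and only if $s\geq\lambda_S(y)$. In this case, the inequality is strict for
 all $S'\subsetneq S$.
\end{lemma}
\begin{proof}
 Suppose that all coordinates of $z\in\mathbb C^K$ have positive imaginary part. By induction on
 $|S|$, it holds $Q_S(z)\neq0$ and, for every $a\in S$, the quotient
 \[ \frac{Q_S(z)}{Q_{S\setminus\{a\}}(z)}
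    =z_a-\sum_{b\in S\setminus\{a\}}\bigg(\frac{Q_{S\setminus\{a\}}(z)}{Q_{S\setminus\{a,b\}}(z)}\bigg)^{-1} \]
 has positive imaginary part. Since $Q_S$ has real coefficients, the first claim follows.

 Now, let $z\in\R^K$ with $Q_{S'}(z)\geq0$ for all $S'\subset S$. If there were a proper subset
 $S'$ of $S$ with $Q_{S'}(z)=0$, we could choose a minimal one, which is not empty. For
 $a\in S\setminus S'$, equation~\eqref{eq:rec} would then give $Q_{S'\cup\{a\}}(z)<0$. This proves
 the strict inequality. Moreover, since the polynomials are affine in each variable,
 \[ Q_{S'}(z+s\one)=\sum_{S''\subset S'}s^{|S''|}Q_{S'\setminus S''}(z)\geq s^{|S'|}
    \quad\mbox{for all }s>0\mbox{ and }S'\subset S. \]
 Hence, the set of all $s$ with $Q_{S'}(y+s\one)\geq0$ for all $S'\subset S$ is a half-line
 $[s_0,\infty)$, and $Q_S(y+s\one)>0$ for $s>s_0$. The strict inequalities at $s_0$ and the
 minimality of $s_0$ force $Q_S(y+s_0\one)=0$, i.e., $s_0=\lambda_S(y)$.
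\end{proof}

With $\lambda:=\lambda_{[K]}$, we obtain $\cH=\{\lambda\leq0\}$. Let $\cH_0:=\{\lambda=0\}$. It holds
$z+\lambda(z)\one\in\cH_0$ for all $z\in\R^K$. Every $y\in\cH_0$ satisfies $Q(y)=0$ and $Q_S(y)>0$
for all $S\subsetneq[K]$, so that we can define
\[ p(y):=\frac{\nabla Q(y)}{DQ(y)}\in\Delta^\circ. \]

\begin{lemma}\label{lem:min}
 For every $p\in\Delta^\circ$, there exists $y\in\cH_0$ with $p=p(y)$ and $v(p)=p\cdot y$.
\end{lemma}
\begin{proof}
 The set $\cH\subset\R^K_+$ is closed and not empty, so that the infimum in the definition of
 $v(p)$ is attained at some $y$. Since $y+\lambda(y)\one\in\cH$, it holds $y\in\cH_0$. Near $y$,
 the set $\cH$ coincides with $\{Q\geq0\}$, and $\nabla Q(y)\neq0$. Hence, the vector $p$ is a
 multiple of $\nabla Q(y)$.
\end{proof}

\begin{lemma}\label{lem:zeros}
 Let $y\in\cH_0$, $p:=p(y)$, $r:=p\cdot y$ and $E_a:=y_a-r/2$. For fixed $a\in[K]$, denote by
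 $-d_1,\dots,-d_{K-1}$ the zeros of $s\mapsto\partial_aQ(y+s\one)$, counted with multiplicity, and
 define
 \[ \psi(s):=\sum_{j=1}^{K-1}\frac{s^2}{d_j^2(d_j+s)}. \]
 Then, the following statements are valid:
 \begin{enumerate}
  \item It holds $d_j\geq1/y_a>0$ for all $j$ and $E_a=p_a\sum_jd_j^{-3}\in(0,y_a]$.
  \item It holds $y+s(\one-e_a/p_a)+\psi(s)e_a\in\cH$ for all $s>-\min_jd_j$.
  \item It holds $r=D^2Q(y)/DQ(y)$, $\sum_ap_aE_a=r/2$ and $\sum_ap_ay_aE_a\leq K-1+r^2/2$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Let $P(s):=\partial_aQ(y+s\one)=\prod_j(s+d_j)$. Lemma~\ref{lem:HL} with $S=[K]\setminus\{a\}$
 shows that $d_j>0$ for all $j$. For every $s>-\min_jd_j$ and $\gamma\in\R$,
 equation~\eqref{eq:rec} implies
 \begin{equation}\label{eq:factor}
  Q(y+s\one+\gamma e_a)=P(s)\bigg(y_a+s+\gamma-\sum_{j=1}^{K-1}\frac1{d_j+s}\bigg).
 \end{equation}
 Choosing $s=\gamma=0$ gives $y_a=\sum_j1/d_j$. Consequently, it holds $d_j\geq1/y_a$ and
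 $P'(0)=y_aP(0)$, and the bracket equals $\gamma+s(1+\sum_jd_j^{-2})-\psi(s)$. We set $\gamma=0$,
 differentiate once and twice at $s=0$ and use $P(0)=p_aDQ(y)$ to obtain
 \[ \frac1{p_a}=1+\sum_{j=1}^{K-1}d_j^{-2}\quad\mbox{and}\quad
    \frac{D^2Q(y)}{DQ(y)}=2y_a-2p_a\sum_{j=1}^{K-1}d_j^{-3}. \]
 Summing $D\partial_aQ(y)=P'(0)=p_ay_aDQ(y)$ over $a$ yields $D^2Q(y)=rDQ(y)$. This proves
 statement~(i) and the first identity in statement~(iii). The second identity follows from the
 definition of $E_a$.

 Let $z$ be the vector in statement~(ii). It corresponds to $\gamma=\psi(s)-s/p_a$, for which the
 bracket in equation~\eqref{eq:factor} vanishes. For fixed $\gamma$, the bracket is strictly
 increasing in $s$. Hence, it holds $Q(z+s'\one)>0$ for all $s'>0$ and thus $z\in\cH$.

 Finally, we have $P''(0)/P(0)=y_a^2-\sum_jd_j^{-2}=y_a^2-1/p_a+1$. Multiplying by $p_a$ and
 summing over $a$ gives
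 \[ \sum_{a=1}^Kp_ay_a^2=K-1+\frac{D^3Q(y)}{DQ(y)}. \]
 By Rolle's theorem, the polynomial $s\mapsto DQ(y+s\one)$ has only real zeros. It is therefore
 log-concave near $s=0$, which means that $D^3Q(y)/DQ(y)\leq r^2$. The remaining claim follows from
 $\sum_ap_ay_aE_a=\sum_ap_ay_a^2-r^2/2$.
\end{proof}

\section{The path tree}

Fix $a\in[K]$. The vertices of the tree $\T_a$ are the sequences $u=(u_1,\dots,u_k)$ of distinct
arms with $u_1=a$. Two vertices are adjacent, written $u\sim w$, if one arises from the other by
appending an arm. The root is $o:=(a)$, and $[u]:=u_k$ denotes the last arm of $u$. Sums over
$\{u,w\}$ run through all edges. The marginal $\bar\rho\in\R^K_+$ of a function
$\rho\colon\T_a\to\R_+$ is defined by $\bar\rho_i:=\sum_{u\colon[u]=i}\rho_u$.

\begin{lemma}\label{lem:tree}
 The following statements are valid:
 \begin{enumerate}
  \item It holds $2\sum_{\{u,w\}}\sqrt{\rho_u\rho_w}\leq v(\bar\rho)$ for all $\rho\colon\T_a\to\R_+$.
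  \item Let $y\in\cH_0$ and $r:=p(y)\cdot y$. Then, there exist $\rho\colon\T_a\to(0,\infty)$ and
   $\chi\colon\T_a\to[0,y_a]$ with $\bar\rho=p(y)$, $\chi_o=y_a$ and
   \[ 2\sum_{\{u,w\}}\sqrt{\rho_u\rho_w}=r,\qquad\sum_u\rho_u\chi_u=\frac r2,\qquad
      \sum_{\{u,w\}}\sqrt{\rho_u\rho_w}\,(\chi_u-\chi_w)^2=y_a-\frac r2. \]
 \end{enumerate}
\end{lemma}
\begin{proof}
 For $u=(u_1,\dots,u_k)$, consider the polynomial $f_u:=Q_{[K]\setminus\{u_1,\dots,u_k\}}$. It holds
 $f_o=\partial_aQ$, and equation~\eqref{eq:rec} takes the form
 \begin{equation}\label{eq:eigen}
  y_{[u]}f_u-\sum_{w\sim u}f_w=Q\,1_{\{u=o\}}\quad\mbox{for all }u\in\T_a.
 \end{equation}

 First, we prove statement~(i). At a point $y\in\cH_0$, it holds $Q=0$ and $f_u>0$. Hence, for
 every $\phi\colon\T_a\to\R$, equation~\eqref{eq:eigen} implies
 \begin{equation}\label{eq:ground}
  \sum_uy_{[u]}\phi_u^2-2\sum_{\{u,w\}}\phi_u\phi_w
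  =\sum_{\{u,w\}}f_uf_w\Big(\frac{\phi_u}{f_u}-\frac{\phi_w}{f_w}\Big)^2\geq0.
 \end{equation}
 Choosing $\phi=\sqrt\rho$ gives $2\sum_{\{u,w\}}\sqrt{\rho_u\rho_w}\leq\bar\rho\cdot y$. Since every
 element of $\cH$ dominates an element of $\cH_0$, the claim follows.

 Second, we apply $\partial_i$ to equation~\eqref{eq:eigen}, multiply by $f_u$ and sum over $u$.
 The adjacency relation is symmetric, so that a second application of equation~\eqref{eq:eigen}
 yields the polynomial identity
 \begin{equation}\label{eq:CD}
  \sum_{u\colon[u]=i}f_u^2=f_o\,\partial_iQ-Q\,\partial_if_o.
 \end{equation}
 Summing over $i$ and applying $D$ leads to
 \begin{equation}\label{eq:CD2}
  2\sum_uf_u\,Df_u=f_o\,D^2Q-Q\,D^2f_o.
 \end{equation}

 Third, we evaluate all polynomials at $y\in\cH_0$ and define
 \[ \rho_u:=\frac{f_u^2}{f_o\,DQ}\quad\mbox{and}\quad\chi_u:=\frac{Df_u}{f_u}\geq0. \]
 Equation~\eqref{eq:CD} gives $\bar\rho=p(y)$ and equation~\eqref{eq:rec} gives $\chi_o=y_a$. For
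 $\phi=\sqrt\rho$, the right-hand side of equation~\eqref{eq:ground} vanishes, which is the first
 identity. The second one follows from equation~\eqref{eq:CD2} and Lemma~\ref{lem:zeros}(iii).
 Next, we apply $D$ to equation~\eqref{eq:eigen}, subtract $\chi_u$ times equation~\eqref{eq:eigen}
 and multiply by $f_u/(f_o\,DQ)$ to obtain
 \begin{equation}\label{eq:poisson}
  \rho_u+\sum_{w\sim u}\sqrt{\rho_u\rho_w}\,(\chi_u-\chi_w)=1_{\{u=o\}}.
 \end{equation}
 Multiplying by $\chi_u$ and summing over $u$ proves the third identity. Finally, let $w$ be a
 child of $u$. Summing equation~\eqref{eq:poisson} over $w$ and all its descendants shows that
 $\sqrt{\rho_u\rho_w}(\chi_u-\chi_w)$ equals the total mass of these vertices. Hence, the function
 $\chi$ decreases away from the root, and we obtain $\chi\leq y_a$.
\end{proof}

\begin{corollary}\label{cor:H}
 It holds $\cH=\{z\in\R^K\colon p\cdot z\geq v(p)\mbox{ for all }p\in\Delta\}$ and
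 \[ \max_{p\in\Delta}v(p)=h_K\leq2\sqrt{K-1}. \]
\end{corollary}
\begin{proof}
 Lemma~\ref{lem:tree} implies $v(p(y))=p(y)\cdot y$ for all $y\in\cH_0$. If $z\notin\cH$, then
 $\lambda(z)>0$ and $y:=z+\lambda(z)\one$ satisfies $p(y)\cdot z<v(p(y))$. This proves the first
 claim. Since $Q(s\one)=\He_K(s)$, it holds $h_K\one\in\cH_0$. Hence, we obtain $v\leq h_K$ on
 $\Delta$ with equality at $p(h_K\one)$. The zeros of $\He_K$ are the eigenvalues of the symmetric
 tridiagonal matrix with zero diagonal and off-diagonal entries $1,\sqrt2,\dots,\sqrt{K-1}$. Its
 row sums are at most $2\sqrt{K-1}$.
\end{proof}

\section{Basic estimates for the Bhattacharyya coefficient}

For $\alpha,\alpha'\in[-1,1]$, let
$\BC(\alpha,\alpha'):=\frac12\sum_\pm\sqrt{(1\pm\alpha)(1\pm\alpha')}\in[0,1]$.

\begin{lemma}\label{lem:BC}
 The following statements are valid:
 \begin{enumerate}
  \item It holds $c(\alpha-\alpha')+c'\BC(\alpha,\alpha')\leq(4c^2+(c')^2)^{1/2}$ for all $c,c'\geq0$.
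  \item If $\alpha^2,(\alpha')^2\leq\epsilon/2$ for some $\epsilon\in[0,1]$, then
   $1-\BC(\alpha,\alpha')\leq\frac{1+\epsilon}{8}(\alpha-\alpha')^2$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Write $\alpha=\cos2\theta$ and $\alpha'=\cos2\theta'$ with $\theta,\theta'\in[0,\pi/2]$. It holds
 $\BC(\alpha,\alpha')=\cos(\theta-\theta')$ and $|\alpha-\alpha'|\leq2|\sin(\theta-\theta')|$, so
 that statement~(i) follows from the Cauchy--Schwarz inequality. Under the condition in
 statement~(ii), the mean value theorem for the arccosine gives
 \[ 1-\BC(\alpha,\alpha')\leq\frac{(\theta-\theta')^2}{2}
    \leq\frac{(\alpha-\alpha')^2}{8(1-\epsilon/2)}\leq\frac{1+\epsilon}{8}(\alpha-\alpha')^2.\qedhere \]
\end{proof}

\end{document}
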